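\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\bZ{{\mathbb Z}}
\def\bT{{\mathbb T}}
\def\A{{\cal A}}
\def\I{{\cal I}}
\def\J{{\cal J}}
\def\ri{{\mathrm{i}}}
\def\ep{\varepsilon}
\def\vol{\mathrm{vol}}

\begin{document}

\begin{center}
{\Large\bf Global rigidity of Calogero type models on the circle}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Classical many-body systems with inverse square repulsion at collisions and an otherwise arbitrary real-analytic periodic potential are studied for the root systems $A_n$ $(n\geq2)$, $D_n$, $E_n$ and $BC_n$ $(n\geq3)$. For pair interactions we prove a zero-one law. Either the system is an elliptic or trigonometric Calogero-Moser-Inozemtsev model, or the region of phase space where it is Liouville integrable has density zero at high energy. The integrals are only required to be of class $C^2$, {\em nothing is assumed about their dependence on the momenta}, and the potential need not be close to an integrable one. When arbitrary many-body forces are allowed, the same models are the only ones whose integrals remain independent for all large regular momenta.

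\bigskip\noindent
\textbf{Mathematics Subject Classifications (2020).} 37J30, 37J35, 37J40, 70H06.

\bigskip\noindent
\textbf{Key words.} Calogero-Moser systems, $BC_n$ Sutherland model, non-integrability, periodic tori.
\end{abstract}

\section{Introduction}

The models of Calogero, Sutherland and Moser and their root system versions \cite{OP} form a short list of integrable examples within a large class of natural Hamiltonians. The best known members of this class describe identical particles on a circle,
\begin{equation}
H_{A_n}=\frac12\sum_{j=1}^{n+1}p_j^2+\sum_{j<k}v(q_j-q_k),
\label{1.1}
\end{equation}
or particles on an interval that also interact with their mirror images,
\begin{equation}
H_{BC_n}=\frac12\sum_{j=1}^{n}p_j^2+\sum_{j<k}\bigl(v(q_j-q_k)+v(q_j+q_k)\bigr)+\sum_{j=1}^n w(q_j).
\label{1.2}
\end{equation}
They are integrable if $v$ is a multiple of the Weierstrass function and $w$ belongs to the four parameter family of Inozemtsev \cite{Ino}. For the Sutherland potentials, Hamiltonian reduction traces the integrability back to free motion on a Lie group. This was found in \cite{KKS} for (\ref{1.1}), and by Feh\'er and Pusztai \cite{FP} for (\ref{1.2}) with three independent couplings.

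Such constructions do not tell us whether the list is complete. The uniqueness theorems known to us prescribe the shape of the integrals in advance. They start from an ansatz for the Lax pair \cite{BC}, from a cubic integral \cite{Bra}, or from commuting differential operators with given symbols \cite{OS,Osh}. Kozlov's work on particles on a circle \cite{Koz} likewise concerns polynomial integrals. Liouville integrability involves no such restriction. The same gap separates the algebraic version of Birkhoff's conjecture on billiards from the conjecture itself, for which see \cite{KS,BM}. A related rigidity problem for the Toda lattice is studied in \cite{KKT}.

Here we close this gap for analytic potentials with an inverse square core. Consider for instance the relative motion in (\ref{1.1}) for at least three particles. Suppose that $v$ is even, $2\pi$-periodic and real-analytic except for a repulsive double pole at collisions. We show that if $v$ is not of Weierstrass or Sutherland form, then the part of the phase space that carries a complete set of independent commuting $C^2$ integrals has vanishing relative volume at high energy. The analogous statement holds for (\ref{1.2}) with $n\geq3$, and for $D_n$ and $E_n$. Under a stronger integrability hypothesis, similar in spirit to Hopf type rigidity \cite{BP}, we also prove that the forces must be pairwise.

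In Section 2 we remove all collisions, including the multiple ones, and turn the high energy dynamics into an analytic perturbation of free motion on a torus. In Section 3 we show that integrability forces the vanishing of certain sums over trees. These conditions are solved in Section 4, which ends with the precise statement of the main result. Section 5 discusses the hypotheses.

\section{From Sutherland type models to perturbed free motion}

Let $\Delta\subset\bR^n$ be a root system of type $A_n$ $(n\geq2)$, $D_n$ $(n\geq 4)$ or $E_n$ with $\alpha\cdot\alpha=2$, or let $\Delta=\{\pm e_j\pm e_k,\pm e_j\}$ with $n\geq3$. We refer to the latter as the $BC_n$ case. Roots of squared length $2$ are called long, and a vector is {\em regular} if it is orthogonal to no root. Let $W$ be the Weyl group, and put $\Lambda:=2\pi\bZ\Delta$ and $\bT:=\bR^n/\Lambda$.

The {\em mirrors} in $\bT$ and in $\bT_\bC:=\bC^n/\Lambda$ are given by $\alpha\cdot q\in2\pi\bZ$ for long $\alpha$, and in the $BC_n$ case also by $q_j\in\pi\bZ$. The group $W$ permutes the components of their complement in $\bT$ simply transitively. We fix one component, the alcove $\A$. The fundamental characters $\chi=(\chi_1,\dots,\chi_n)$ of the corresponding simply connected group (of type $C_n$ in the $BC_n$ case) are $W$ invariant trigonometric polynomials that embed $\A$ analytically into $\bC^n$.

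For $-1<\rho<1$ define
\begin{equation}
\wp_\rho(x):=\frac1{4\sin^2(x/2)}-2\sum_{a\geq1}\frac{a\rho^a}{1-\rho^a}\cos ax.
\end{equation}
For $\rho=e^{\ri\tau}\neq0$ this is the Weierstrass function with periods $2\pi$ and $\tau$, up to an additive constant. We study the Hamiltonians
\begin{equation}
H=\frac12|p|^2+V(q),\qquad V=V_0+U,
\label{ham}
\end{equation}
on $T^*\A$. Here $U$ is {\em any} real-analytic $W$ invariant function on $\bT$, and
\begin{equation}
V_0:=g^2\sum_\alpha\wp_0(\alpha\cdot q)+\sum_j\bigl(g_1^2\wp_0(q_j)+g_2^2\wp_0(q_j+\pi)\bigr),\qquad g,g_1,g_2>0,
\end{equation}
is the Sutherland potential. The first sum runs over the long roots modulo sign, and the second is present only in the $BC_n$ case. We say that $V$ is of {\em pair type} if
\begin{equation}
V=\sum_\alpha v(\alpha\cdot q)+\sum_jw(q_j)
\end{equation}
with even $2\pi$-periodic functions $v,w$ that differ from those of $V_0$ by real-analytic functions. It is of {\em Calogero type} if moreover, up to additive constants, $v=g^2\wp_\rho$ and
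\begin{equation}
w(x)=g_1^2\wp_\rho(x)+g_2^2\wp_\rho(x+\pi)-2\sum_{a\geq1}\frac{aZ_a}{1-\rho^a}\cos ax,\qquad Z_{a+2}=\rho Z_a,
\label{ino}
\end{equation}
with real $Z_1,Z_2$. For $\rho\neq0$ the last term of (\ref{ino}) is a combination of $\wp_\rho(x+\tau/2)$ and $\wp_\rho(x+\pi+\tau/2)$, so this is Inozemtsev's potential. For $\rho=0$ it is a combination of $\cos x$ and $\cos2x$.

We use the following known fact. See \cite{Opd} for $V_0$, \cite[Section 3]{EFMV} for $\rho\neq0$, and \cite{Osh} for (\ref{ino}) with $\rho=0$.
\begin{itemize}
\item[(P)] A Calogero type Hamiltonian has $n$ real integrals $F_1,\dots,F_n$ in involution that are polynomial in $p$. Their coefficients are meromorphic on $\bT_\bC$, with poles only at the poles of $V$. Their top degree parts are basic $W$ invariants $f_1(p),\dots,f_n(p)$.
\end{itemize}
Recall that the differentials $df_j$ are independent at every regular $p$.

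Define the {\em integrable region} $\I\subset T^*\A$ of (\ref{ham}) as follows. A point $x$ belongs to $\I$ if some invariant open neighbourhood of $x$ carries $n$ first integrals of class $C^2$ that are in involution and have independent differentials at $x$. The set $\I$ is open. Put
\begin{equation}
d(s):=\frac{\vol(\I\cap\{|p|<s\})}{\vol(T^*\A\cap\{|p|<s\})}.
\label{dens}
\end{equation}
We call $H$ {\em totally integrable at high energy} if, for every compact set $C$ of points $(q,p)\in T^*\A$ with regular $p$, all the points $(q,sp)$ with $(q,p)\in C$ lie in $\I$ once $s$ is large enough. This implies $d(s)\to1$. By (P), every Calogero type Hamiltonian has this property.

The scaling $p\mapsto\ep p$ carries the trajectories of $H$ to those of
\begin{equation}
H_\ep:=\frac12|p|^2+\ep^2V,
\end{equation}
and carries $\I$ to the integrable region $\I_\ep$ of $H_\ep$. The limit $\ep\to0$ is singular at the walls, and our first task is to regularize it. For $A_n$ and $BC_n$ one could use the explicit action-angle maps of \cite{Rui,FG}, which suggested the lemma below. We give a direct argument that covers all cases.

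\begin{lemma}
Let $D$ be a closed ball of regular vectors. There is a real function $K_\ep(\theta,J)$, holomorphic in $(\theta,J,\ep)$ near $\bT\times D\times\{0\}$, with $K_0=\frac12|J|^2$ and the following properties.

{\rm(a)} For small $\ep>0$ there is a real-analytic symplectic local diffeomorphism $\Psi_\ep:\bT\times D\to T^*\A$ with $H_\ep\circ\Psi_\ep=K_\ep$. For $\sigma\in W$ we have $\Psi_\ep(\theta,J)=(\sigma\theta,\sigma J)+O(\ep)$ in the $C^1$ sense on compact subsets of $\sigma^{-1}\A\times D$.

{\rm(b)} For every small regular $\eta$ and all sufficiently small $\ep$, there is a holomorphic symplectic map $\psi_\ep=\mathrm{id}+O(\ep)$ on a fixed neighbourhood of $(\bT+\ri\eta)\times D$ with $H_\ep\circ\psi_\ep=K_\ep$.
\end{lemma}

\begin{proof}
Let $X\subset\bT_\bC$ be the complement of the mirrors. We work with power series in $\ep$ that converge uniformly on each compact set of the other variables, for $\ep$ small depending on the set. If the coefficients of such a series extend holomorphically across some mirrors, then the series converges there too. This follows from the maximum principle on small circles in a regular direction, since these avoid the mirrors.

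By (P), the Hamiltonian $H^0_\ep:=\frac12|p|^2+\ep^2V_0$ has commuting integrals $F^\ep=f(p)+O(\ep)$. For $I$ near $D$ and $q\in X$, the equations $F^\ep=f(I)$ have a solution $p=P(q,I,\ep)=I+O(\ep)$. The form $P\cdot dq$ is closed.

Near a point that lies on exactly one mirror, take orthonormal coordinates $(x,y)$ in which the mirror is $x=0$. By the reflection symmetry, $V_0-c/(2x^2)$ is a holomorphic function of $(x^2,y)$ for some constant $c$. With $\zeta:=xp_x$, put
\begin{equation}
\tilde p:=p_x\sqrt{1+\ep^2c/\zeta^2},\qquad \tilde x:=\zeta/\tilde p.
\end{equation}
Then
\begin{equation}
\tilde p^{\,2}=p_x^2+\frac{\ep^2c}{x^2},\qquad x^2=\tilde x^2+\frac{\ep^2c}{\tilde p^{\,2}},\qquad p_x\,dx-\tilde p\,d\tilde x=-\frac{\ep^2c\,d\zeta}{\zeta^2+\ep^2c}.
\label{chart}
\end{equation}
The last form has a single-valued primitive as a series in $\ep$, so the change of variables is exact symplectic. In the new variables $H_\ep^0$ is holomorphic across $\tilde x=0$.

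The same is true of $F^\ep=\sum\ep^rF^{(r)}$. Indeed, if the lower coefficients have no pole at $\tilde x=0$, then $\{H^0_\ep,F^\ep\}=0$ shows that $(\tilde p\,\partial_{\tilde x}+p_y\cdot\partial_y)F^{(r)}$ has none. Since $\tilde p\neq0$, this operator would raise the order of a pole of $F^{(r)}$. Hence in the new variables the level set $F^\ep=f(I)$ is a holomorphic Lagrangian graph across $\tilde x=0$. In particular, $P\cdot dq$ has zero period around every mirror.

The periods of $P\cdot dq$ therefore factor through $H_1(\bT_\bC)=\Lambda$, and we can write
\[
P\cdot dq=d_q(J\cdot q+S),\qquad J=I+O(\ep),\quad S=O(\ep).
\]
Here $S$ is single-valued on $X$ and is normalized to vanish at a fixed point of $\A$. By complex conjugation, $J$ and $S|_\A$ are real for real $I,\ep$. Taking $J$ as the parameter, the function $J\cdot q+S$ generates a symplectic map $\psi_\ep:(\theta,J)\mapsto(q,p)$ on $X\times D$, with $\theta=q+\partial_JS$. The function $H^0_\ep\circ\psi_\ep=:E_\ep(J)$ does not depend on $\theta$.

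Subtracting the primitive in (\ref{chart}) gives the generating function in the new variables, and it is holomorphic across $\tilde x=0$. Thus $\tilde x$, $\tilde p$ and $y$, and hence also $x^2$, are holomorphic in $(\theta,J,\ep)$ across the generic points of the mirror.

Now let $\phi$ be $W$ invariant and holomorphic near $\bT$, and put $\hat\phi:=\phi\circ q\circ\psi_\ep$. Since $\phi$ is even in $x$, the Taylor coefficients of $\hat\phi$ are holomorphic outside a set of codimension two, and so they are holomorphic everywhere. Thus $\hat\phi=\phi(\theta)+O(\ep)$ is holomorphic near $\bT\times D\times\{0\}$. Setting $K_\ep:=E_\ep+\ep^2\hat U$ gives (b).

Finally, fix a small $\ep>0$ and a small closed ball $B\subset\A$. The map $\psi_\ep$ is real on $B\times D$. The trajectory $q(t)$ of $H^0_\ep$ that starts at $\psi_\ep(\theta,J)$ satisfies
\[
\chi(q(t))=\hat\chi(\theta+t\nabla E_\ep(J),J,\ep)
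\]
for small $t$, and therefore for all real $t$ by analyticity. By conservation of energy these trajectories stay in one compact subset of $\A$. The lines on the right are dense in $\bT$ for a dense set of $J$, so $\hat\chi(\bT\times D)\subset\chi(\A)$. We may then define $\Psi_\ep$ by $q:=\chi^{-1}\circ\hat\chi$ and $p:=\nabla E_\ep\cdot\partial_\theta q$. This map is real-analytic and equals $\psi_\ep$ on $B\times D$. By analytic continuation it is symplectic and $H_\ep\circ\Psi_\ep=K_\ep$. The last claim in (a) follows from $\hat\chi=\chi(\theta)+O(\ep)$.
\end{proof}

\section{Resonance conditions from integrability}

Poincar\'e's method requires integrals that depend regularly on the small parameter. We have no information of this kind, and we shall continue invariant tori in $\ep$ instead.

Choose concentric balls $D_1\subset D_2\subset D_3\subset D$ with strictly increasing radii. Multiply $K_\ep-K_0$ by a cut-off function of $J$ that is supported inside $D$ and equals $1$ near $D_3$. For small $\ep$ this gives a uniformly convex Hamiltonian on $T^*\bT$, with Lagrangian $\frac12|\dot\theta|^2+O(\ep)$. We use the following classical facts from the calculus of variations:
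\begin{itemize}
\item action minimizers with fixed end points in $\bR^n$ exist and are trajectories;
\item trajectories on an invariant Lagrangian graph minimize on every time interval;
\item a proper subsegment of a minimizer is the unique minimizer between its end points, and these points are not conjugate.
\end{itemize}

Call $\omega$ {\em rational} if $h:=T\omega\in\Lambda$ for some positive integer $T$, which we take minimal. An {\em $\omega$-torus} is an invariant Lagrangian $C^1$ graph over $\bT$ on which every trajectory satisfies $\theta(T)=\theta(0)+h$. The next lemma adapts the dichotomy proved for twist maps by Arnaud, Massetti and Sorrentino \cite{AMS}. The estimate that begins its proof follows an idea of Bernstein and Katok \cite{BK}.

\begin{lemma}
There is an $\ep_0>0$ such that, for every rational $\omega\in D_2$, the set of $\ep\in(0,\ep_0)$ that admit an $\omega$-torus is either discrete or the whole interval.
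\end{lemma}

\begin{proof}
We first show that $J$ varies only by $O(\sqrt\ep)$ along any minimizer, however long. Since $\dot J=O(\ep)$ and $\dot\theta=J+O(\ep)$, this holds on time intervals of length $O(t_0)$, where $t_0:=\ep^{-1/2}$. Take two disjoint intervals of length $t_0$, with mean velocities $v_1,v_2$, and take $\lambda\in\Lambda$. Add $\lambda/t_0$ to the velocity on the first interval and subtract it on the second. The piece in between is translated by $\lambda$ and keeps its action. Minimality gives
\[
\lambda\cdot(v_1-v_2)+|\lambda|^2/t_0+O(\ep t_0)\geq0.
\]
Letting $\pm\lambda$ run through a basis of $\Lambda$, we get $v_1-v_2=O(\sqrt\ep)$, as claimed. We can thus choose $\ep_0$ so that all minimizers with mean velocity in $D_2$ stay in $\bT\times D_3$, where the Hamiltonian is analytic.

Suppose that $\omega$-tori exist for distinct values $\ep_k\to\ep_*\in(0,\ep_0)$. For each $\theta$, a subsequence of their trajectories through $\theta$ converges to a trajectory for $\ep_*$ that minimizes on every interval. Hence at $\ep_*$ the minimizer from $\theta$ to $\theta+h$ in time $T$ is unique, and its end points are not conjugate. By compactness and the implicit function theorem, the minimizer remains unique for $\ep$ near $\ep_*$, and its initial momentum $\J(\theta,\ep)$ is analytic near $\bT\times\{\ep_*\}$.

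For large $k$ the graph of $\J(\cdot,\ep_k)$ is the given $\omega$-torus. The equations
\[
d_\theta(\J\cdot d\theta)=0,\qquad d_\theta K_\ep(\theta,\J)=0
\]
therefore hold at these $\ep_k$, and so for all $\ep$ near $\ep_*$. They say that the graph is Lagrangian and invariant, so it is an $\omega$-torus. The accumulation points of our set thus form an open and closed subset of $(0,\ep_0)$ that is contained in the set.
\end{proof}

Now fix a regular rational $\omega\in D_2$. Near $\ep=0$ the implicit function theorem gives a unique $\J(\theta,\ep)$ close to $\omega$ whose trajectory satisfies $\theta(T)=\theta+h$. It is holomorphic near $\bT\times\{0\}$, and so is the defect $J(T)-J(0)$ of this trajectory. We call $\omega$ {\em persistent} if the defect vanishes identically. This is the case if $\omega$-tori exist for all small $\ep>0$.

To exploit persistence we leave the real domain. For a small regular $\eta$, expand
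\begin{equation}
V(q)=\sum_\mu V_\mu e^{\ri\mu\cdot q}\qquad\hbox{near }\bT+\ri\eta.
\label{four}
\end{equation}
The coefficients depend only on the Weyl chamber of $\eta$. The lattice vectors $\mu\neq0$ with $V_\mu\neq0$ are the {\em modes} of $V$. For a lattice vector $m\neq0$ orthogonal to $\omega$ and for $r\geq1$, put
\begin{equation}
R_r(m,\omega):=\sum_{\Gamma}\ \sum_{\mu_1+\dots+\mu_r=m}V_{\mu_1}\cdots V_{\mu_r}\prod_{\{j,k\}\in\Gamma}\frac{\mu_j\cdot\mu_k}{(\omega\cdot\nu_{jk})^2}.
\label{tree}
\end{equation}
Here $\Gamma$ runs over the trees on $\{1,\dots,r\}$, and $\nu_{jk}$ is the sum of the $\mu_i$ on one side of the edge $\{j,k\}$. The choice of side is immaterial, and terms with a zero denominator are omitted. The sum converges absolutely because $\omega\cdot\nu_{jk}\in(2\pi/T)\bZ$.

\begin{lemma}
If $\omega$ is persistent, then all the sums $R_r(m,\omega)$ vanish, for every chamber of $\eta$.
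\end{lemma}

\begin{proof}
Apply $\psi_\ep$ to the periodic trajectories that start at complex points $\theta$ near $\bT+\ri\eta$. We obtain solutions of $\ddot q=-\ep^2\nabla V(q)$ of the form
\[
q(t)=\vartheta+\omega t+\xi(t),
\]
where $\xi=O(\ep)$ is $T$-periodic with time average $\langle\xi\rangle=0$. As $\vartheta=\theta+O(\ep)$, every $\vartheta\in\bT+\ri\eta$ occurs. The equation of motion splits into
\[
\xi=\ep^2\,{\cal G}\,\nabla V(\vartheta+\omega t+\xi),\qquad \langle\nabla V(\vartheta+\omega t+\xi)\rangle=0,
\]
where ${\cal G}$ annihilates constants and multiplies $e^{\ri\nu t}$ by $\nu^{-2}$.

The first equation has a unique small solution, which is analytic in $\ep^2$. Iterating it gives the usual expansion in labelled rooted trees (cf.~\cite{Gal}). A tree with $r$ vertices has weight $1/r!$, a vertex contributes $V_{\mu_j}$, the root contributes a further factor $\ri\mu_{\rm root}$, and an edge contributes $-\ep^2\mu_j\cdot\mu_k/(\omega\cdot\nu_{jk})^2$. Averaging in time and summing over the choice of the root, we find
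\[
\langle\nabla V\rangle=\sum_{r\geq1}\frac{(-\ep^2)^{r-1}}{r!}\sum_{m\perp\omega,\ m\neq0}\ri m\,R_r(m,\omega)\,e^{\ri m\cdot\vartheta}.
\]
This vanishes for all $\vartheta$ and all small $\ep$.
\end{proof}

Let $\Omega$ be the set of regular rational $\omega$ for which the conclusion of Lemma 3 holds. It is $W$ invariant.

\begin{proposition}
{\rm(i)} If $\limsup_{s\to\infty}d(s)>0$, then $\Omega$ contains all rational points of a non-empty open set.

{\rm(ii)} If $H$ is totally integrable at high energy, then $\Omega$ contains all regular rational vectors.
\end{proposition}

\begin{proof}
(i) Up to an arbitrarily small volume, $\A\times\{|p|<1\}$ is covered by finitely many sets $C\times D_1$, with $C\subset\A$ compact and $D_1$ as above. For one of them, $\vol(\I_\ep\cap(C\times D_1))$ exceeds a positive constant for arbitrarily small $\ep$. This volume is continuous in $\ep$, so the inequality holds on intervals arbitrarily close to $0$. By Lemma 1(a), a similar bound holds for $\Psi_\ep^{-1}(\I_\ep)$ in $\bT\times D_1$.

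By the KAM theorem \cite{Pos}, all of $\bT\times D_1$ except a set of volume $o(1)$ is covered by invariant Lagrangian graphs of $K_\ep$ on which every trajectory is dense. Hence, for uncountably many $\ep<\ep_0$, one such graph meets $\Psi_\ep^{-1}(\I_\ep)$. By the estimate in Lemma 2 we may assume that its frequency vector lies inside $D_2$.

Pull back the $n$ integrals by $\Psi_\ep$. Since all trajectories on the graph are dense, the integrals are defined near the whole graph, and they are constant and independent on it. By the Liouville-Arnold theorem, a neighbourhood is fibred by an $n$ parameter family of invariant Lagrangian graphs with linear flows and continuously varying frequency vectors.

These vectors are distinct. Indeed, take two of the graphs, $J=c_i+\nabla S_i(\theta)$, with energies $E_i$ and frequencies $\omega_i$. Averaging the strict convexity inequality for the Hamiltonian along a trajectory of the first graph gives $E_2-E_1>\omega_1\cdot(c_2-c_1)$. Adding the inequality with $1$ and $2$ exchanged, we get $(\omega_2-\omega_1)\cdot(c_2-c_1)>0$.

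By invariance of domain the frequencies cover a ball in $D_2$, which we may take from a fixed countable base of the topology. One ball then serves for uncountably many $\ep$. By Lemma 2 its rational points are persistent, and Lemma 3 applies.

(ii) Take $D$ centred at $\omega$. Minimizing the action over all curves with $\theta(T)=\theta(0)+h$ gives a periodic trajectory, which lies within $O(\ep)$ of a line of direction $\omega$. Since $\omega$ is regular, all such lines meet one fixed compact set disjoint from the mirrors. By Lemma 1(a) and the hypothesis, the trajectory meets $\Psi_\ep^{-1}(\I_\ep)$ for every small $\ep>0$.

The local flows of the $n$ integrals commute with the flow of $K_\ep$, so they produce an $n$-dimensional manifold of periodic points with the same $T$ and $h$. This manifold lies in the graph of $\J(\cdot,\ep)$. The defect therefore vanishes on an open subset of $\bT$ for every small $\ep>0$, and by analyticity it vanishes identically.
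\end{proof}

\section{Elliptic models from the resonance conditions}

Throughout this section we assume that $\Omega$ contains the rational points of a non-empty $W$ invariant open set $O$ of regular vectors. Call $m\neq0$ {\em admissible} if $m^\perp$ meets $O$. The admissible vectors form an open $W$ invariant cone, and every admissible lattice vector is orthogonal to some $\omega\in\Omega$.

A {\em root plane} is a plane spanned by roots, and it is {\em irreducible} if its roots form a system of type $A_2$ or $B_2$. In an irreducible plane $\Pi$, every sector between adjacent root lines contains an open cone of admissible vectors. Indeed, for $\omega\in O$ the line $\omega^\perp\cap\Pi$ is not a root line, and the Weyl group of $\Pi$ permutes the sectors transitively.

\subsection*{First and second order}

We have $R_1(m,\omega)=V_m$. In case (ii) of the Proposition we can let $O$ consist of all regular vectors, and then every $m$ off the root lines is admissible. So all modes lie on root lines. The lattice points on $\bR\alpha$ are the integer multiples of $\alpha$, and $W$ invariance shows that $V$ is of pair type. From now on we assume this in case (i) as well.

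Call $\alpha$ positive if $\alpha\cdot\eta>0$. For positive roots and $a\in\bZ\setminus\{0\}$, write
\begin{equation}
V_{a\alpha}=-g^2a\,u(a)\quad(\alpha\hbox{ long}),\qquad V_{a\alpha}=-a\,z(a)\quad(\alpha\hbox{ short}).
\end{equation}
Since $\wp_0(x)=-\sum_{a\geq1}ae^{\ri ax}$ for $\mathrm{Im}\,x>0$, we have
\begin{equation}
u(a)+u(-a)=1,\qquad z(a)+z(-a)=\kappa_a:=g_1^2+(-1)^ag_2^2,
\end{equation}
and $u(a)\to1$ as $a\to+\infty$. The potential is of Calogero type precisely if, for all $a\geq1$,
\begin{equation}
u(a)=\frac1{1-\rho^a},\qquad z(a)=\frac{\kappa_a+Z_a}{1-\rho^a},\qquad Z_{a+2}=\rho Z_a.
\label{sol}
\end{equation}
For $\rho\neq0$ these formulae then hold for negative $a$ too, with $Z_a$ extended by the recursion.

Let $m$ be an admissible lattice vector in an irreducible plane $\Pi$. If two distinct irreducible planes meet in a line, they span a subsystem of type $A_3$ or $B_3$, where inspection shows that the line is a root line. Hence any other root plane through $m$ contains only two orthogonal root lines, and contributes nothing to $R_2$. For $\nu\in\Pi$, the number $\omega\cdot\nu$ is a fixed non-zero multiple of $\det(m,\nu)$. A decomposition $m=s\gamma+t\delta$ along positive roots therefore contributes, up to a common factor,
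\[
\frac{V_{s\gamma}}{s}\,\frac{V_{t\delta}}{t}\,\frac{\gamma\cdot\delta}{\det(\gamma,\delta)^2}.
\]
For an $A_2$ plane with simple roots $\alpha,\beta$ and $m=(a+b)\alpha+b\beta$, where $a,b\geq1$, the condition $R_2=0$ reads
\begin{equation}
u(a+b)\bigl(u(a)+u(b)-1\bigr)=u(a)u(b).
\label{A2}
\end{equation}
For a $B_2$ plane and $m=ae_1+be_2$, where $a>b\geq1$ and $\eta_1>\eta_2>0$, it reads
\begin{equation}
z(a+b)\bigl(u(a)+u(b)-1\bigr)=z(a-b)u(b)+z(b-a)u(a).
\label{B2}
\end{equation}
Where $u\neq0$, put $x_a:=1-1/u(a)$. Then (\ref{A2}) becomes
\begin{equation}
x_{a+b}=x_ax_b,\qquad\hbox{with } x_a\to0.
\label{mult}
\end{equation}
Suppose that $x_a=\rho^a$ and $x_b=\rho^b$, and define $Z$ by the middle formula of (\ref{sol}). Multiplying (\ref{B2}) by $(1-\rho^a)(1-\rho^b)$ turns it into
\begin{equation}
Z_{a+b}=\rho^bZ_{a-b}.
\label{Z}
\end{equation}

In case (ii) these relations hold for all $a,b$ in the stated ranges. If $u(a)=0$ for some $a\geq1$, then (\ref{A2}) gives $u(2^ja)=0$ for all $j$, contrary to $u\to1$. Thus $x_a=\rho^a$ with $|\rho|<1$, and (\ref{Z}) with $b=1$ completes (\ref{sol}). {\em So in case {\rm(ii)} the potential is of Calogero type.}

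In case (i), equation (\ref{mult}) holds for all large $a,b$ in some cone $\lambda<b/a<\lambda'$. If $x_a=0$ for a large $a$, then $x$ vanishes at all integers between $(1+\lambda)a$ and $(1+\lambda')a$. Repeating this step gives intervals of zeros whose ratio of end points grows geometrically, so they cover a half-line.

Otherwise $x_a\neq0$ for large $a$. The ratios $y_a:=x_{a+1}/x_a$ then satisfy $y_a=y_{a+b}$ whenever $(a,b)$ and $(a+1,b)$ lie in the cone. Comparing $(a,b)$ with $(a+1,b-1)$ shows that $y_a$ is eventually constant. In both situations (\ref{mult}) gives $x_a=\rho^a$ for all large $a$, with $|\rho|<1$.

Likewise, (\ref{Z}) holds for all large $a,b$ in an open cone. If $\rho=0$, it gives $Z_a=0$ for large $a$. If $\rho\neq0$, comparing $(a,b)$ with $(a+1,b-1)$ gives $Z_{a+2}=\rho Z_a$ for large $a$. We conclude that
\begin{equation}
V=V^*+Q,
\label{split}
\end{equation}
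where $V^*$ is of Calogero type with parameter $\rho$, and $Q$ is a trigonometric polynomial of pair type. The second order conditions available to us need not detect $Q$, so we go further.

\subsection*{The elliptic case $\rho\neq0$}

Suppose that $Q$ has a mode $\mu_0$. Using $W$, we can arrange that
\[
\mu_0=k(\alpha+\beta),\qquad \mu_0\cdot\alpha=\mu_0\cdot\beta=M\neq0,
\]
where $\alpha,\beta$ are positive long roots that span an irreducible plane $\Pi$. If $\mu_0$ is $M$ times a long root, we take the simple roots of an $A_2$ plane and $k=M$. If $\mu_0=Me_1$, we take $e_1\pm e_2$ and $k=M/2$. Normalize $\det(\alpha,\beta)=1$ and consider
\[
m=\mu_0+a\alpha+b\beta,\qquad a,b\in2\bZ.
\]
We let $m$ be large, in a closed admissible cone of $\Pi$ with non-empty interior that meets the root lines and the other root planes only at $0$.

By (P) and part (ii) of the Proposition, $R_3$ vanishes for $V^*$. So the sum of those terms of $R_3$ that contain a factor $Q_\mu$ is zero. For our $m$, such a term has exactly one factor from $Q$. Its other two modes are non-parallel and span $\Pi$, and hence $\mu\in\Pi$. Adding up the three trees on three vertices, we obtain the finite identity
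\begin{equation}
\sum_{\mu\in\Pi}\ \sum_{\{\gamma,\delta\}}Q_\mu\,\frac{V^*_{s\gamma}}s\,\frac{V^*_{t\delta}}t\,G^\mu_{\gamma\delta}(a,b)=0.
\label{third}
\end{equation}
Here $\mu$ runs over the modes of $Q$, the pair $\{\gamma,\delta\}$ runs over the pairs of distinct positive roots of $\Pi$, and $m-\mu=s\gamma+t\delta$. Terms with non-integer $s$ or $t$ are absent. With $d_\nu:=\det(m,\nu)$,
\begin{equation}
G^\mu_{\gamma\delta}=\frac{(\mu\cdot\gamma)(\mu\cdot\delta)}{d_\gamma^2d_\delta^2}+\frac{\gamma\cdot\delta}{d_\mu^2}\left(\frac{s^3\,\mu\cdot\gamma}{d_\delta^2}+\frac{t^3\,\mu\cdot\delta}{d_\gamma^2}\right).
\label{G}
\end{equation}

Both $\alpha$ and $\beta$ belong to $\bZ\gamma+\bZ\delta$, so the integrality and the parities of $s,t$ do not depend on $a,b$. By (\ref{sol}), the left side of (\ref{third}) is a rational function of $a$, $b$, $X:=\rho^{a/2}$ and $Y:=\rho^{b/2}$. It vanishes on arbitrarily large squares of even integers $(a,b)$. Any finite set of the sequences $l\mapsto l^i\rho^{jl}$ is linearly independent on every long enough string of consecutive integers. Therefore (\ref{third}) holds identically in four independent variables $a,b,X,Y$.

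The denominators $1-\rho^s$ and $1-\rho^t$ of a term both vanish at $X=Y=1$ only if $\mu=\mu_0$. Substitute $X=e^{\zeta x}$, $Y=e^{\zeta y}$ and take the coefficient of $\zeta^{-2}$. With $\xi:=x\alpha+y\beta$, this gives
\[
\sum_{\{\gamma,\delta\}}\frac{c_{\gamma\delta}\,G^{\mu_0}_{\gamma\delta}(a,b)}{\det(\xi,\gamma)\det(\xi,\delta)}=0
\]
with constants $c_{\gamma\delta}$. We have $c_{\alpha\beta}\neq0$, because $\alpha$ and $\beta$ are long. The residue at $\det(\xi,\beta)=0$ now expresses $G^{\mu_0}_{\alpha\beta}$ as a linear combination of the $G^{\mu_0}_{\gamma\beta}$ with $\gamma\neq\alpha$.

By (\ref{G}), none of the latter has a pole along the line $d_\alpha=-(b+k)=0$. On the other hand,
\[
G^{\mu_0}_{\alpha\beta}=\frac{M^2}{(a+k)^2(b+k)^2}+\frac{M\,\alpha\cdot\beta}{k^2(a-b)^2}\left(\frac{a^3}{(a+k)^2}+\frac{b^3}{(b+k)^2}\right)
\]
has a double pole there, with coefficient
\[
\frac{M(M-k\,\alpha\cdot\beta)}{(a+k)^2}=\frac{2kM}{(a+k)^2}\neq0.
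\]
This contradiction shows that $Q$ is constant.

\subsection*{The trigonometric case $\rho=0$}

Now $U$ is a trigonometric polynomial. Let $M$ and $N$ be the degrees of its contributions to $v$ and $w$, with $N=0$ if $w$ is absent, and let $v_M,w_N$ be their top Fourier coefficients. We must show that $M=0$ and $N\leq2$.

As in the work of Kozlov and Treshchev \cite{KT}, we use resonances of high order to which only extreme modes can contribute. Given a vector $\ell$, we take $\eta$ in a chamber whose closure contains $-\ell$. Then $\ell\cdot\mu\leq0$ for all modes $\mu$ of $V_0$. Note that no star-shaped tree is omitted from (\ref{tree}), since $\omega$ is regular.

\smallskip
{\em Case 1: $M\geq1$ and $N<2M$.} In the simply laced case take roots with $\alpha\cdot\gamma=1$, and $\ell=\alpha+\gamma$. In the $BC_n$ case take $\alpha=e_1+e_2$, $\gamma=e_1+e_3$ and $\ell=e_1+e_2+e_3$. The modes that maximize $\ell$ are linearly independent and include $M\alpha$ and $M\gamma$.

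Choose an admissible $m=M(j\alpha+l\gamma)$ with $j,l\geq1$, and put $r=j+l$. Only the modes $M\alpha$ and $M\gamma$ occur in $R_r$. Their scalar products are positive, so every term has the sign of $v_M^r$. Hence $R_r\neq0$, a contradiction.

\smallskip
In the two remaining cases we take $\ell=e_1+e_2$ and $m=ae_1+be_2$ with $a,b>0$. Modes on different coordinate axes are orthogonal, so every non-zero term of $R_r$ contains a {\em long} mode, that is, a multiple of a long root.

\smallskip
{\em Case 2: $M\geq1$ and $N\geq2M$.} Choose an admissible $m$ with $a=M+Nj$ and $b=M+Nl$, and put $r=j+l+1$. We have $\ell\cdot\mu\leq N$ for all modes and $\ell\cdot\mu\leq2M$ for long modes, while $\ell\cdot m=2M+N(r-1)$. So only $M(e_1+e_2)$, $Ne_1$ and $Ne_2$ occur.

The number $k$ of long modes is $1$ if $N>2M$, and it is odd if $N=2M$. Thus $v_M^kw_N^{r-k}$ has a fixed sign. All scalar products are non-negative, and a star centred at a long mode gives a non-zero term. Again $R_r\neq0$.

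\smallskip
{\em Case 3: $M=0$ and $N\geq3$.} Take $\eta_1<\eta_2<\dots<\eta_n<0$. Choose an admissible $m$ with $a>b$ and $-a\equiv b\equiv1\pmod N$, and put $r=1+(a+b)/N$. Long modes now satisfy $\ell\cdot\mu\leq0$. A non-zero term therefore consists of one mode $s(e_2-e_1)$, of $j=(a+s)/N$ modes $Ne_1$, and of $l=(b-s)/N$ modes $Ne_2$. Here $1\leq s\leq b$ and $s\equiv1\pmod N$.

Deleting the long mode leaves one rooted forest for each axis, and so
\begin{equation}
R_r=-g^2w_N^{r-1}\sum_s s\,\frac{r!}{j!\,l!}\,\frac{\varphi_j(-s/N)\,\varphi_l(s/N)}{\omega_1^{2j}\,\omega_2^{2l}}.
\label{last}
\end{equation}
Here $\varphi_l(c)$ is a sum over the rooted forests on $l$ labelled vertices. Each component contributes a factor $c$, and each vertex contributes the inverse square of the size of the subtree rooted at it.

The exponential generating function $y(x)$ of the rooted trees with these vertex weights satisfies $(x\partial_x)^2y=xe^y$ and $y(0)=0$. Hence $y=-2\log(1-x/2)$. The generating function of the forests is $e^{cy}$, which gives
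\[
\varphi_l(c)=2^{-l}\,2c\,(2c+1)\cdots(2c+l-1).
\]
Thus $\varphi_l(s/N)>0$. Moreover, $2s/N$ is an even integer plus $2/N\in(0,1)$, and $j>2s/N$. So $\varphi_j(-s/N)$ has an odd number of negative factors and no zero factor. All terms of (\ref{last}) have the same sign, and once more $R_r\neq0$.

\smallskip
We are left with $M=0$ and $N\leq2$, which is the Calogero type potential with $\rho=0$. Together with the Proposition and (P), this proves the following.

\medskip\noindent
{\bf Main result:} {\em Let $H$ be any Hamiltonian (\ref{ham}) of type $A_n$ $(n\geq2)$, $D_n$, $E_n$ or $BC_n$ $(n\geq3)$.

{\rm(A)} If $V$ is of pair type, then the density (\ref{dens}) of the integrable region satisfies
\[
\lim_{s\to\infty}d(s)=\begin{cases}1&\hbox{if $V$ is of Calogero type,}\\ 0&\hbox{otherwise.}\end{cases}
\]
In particular, $V$ is of Calogero type if and only if some region $\{H>E\}$ carries $n$ commuting integrals of class $C^2$ that are independent almost everywhere.

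{\rm(B)} For an arbitrary real-analytic $W$ invariant $U$, the Hamiltonian is totally integrable at high energy if and only if $V$ is of Calogero type.}

\section{Discussion}

For the pair potentials considered here, smooth, real-analytic and polynomial Liouville integrability turn out to be equivalent. Thus the Sutherland models that come from the reductions of \cite{KKS,FP}, taken in their compact form, have no integrable deformations within this class, small or large, besides the elliptic and Inozemtsev ones.

The hypothesis of (B) cannot be weakened to that of (A). For the root system $D_n$ take $U=\sum_j\cos q_j$. This is the Inozemtsev potential with $\rho=g_1=g_2=0$, so it has $n$ polynomial integrals and $d(s)=1$. It is not of pair type for $D_n$, and by (B) it is not totally integrable. Since $D_3=A_3$, the example also gives an integrable four-particle system with many-body forces. We have not classified all the potentials $U$ for which $d(s)$ fails to tend to zero.

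The inverse square core and the analyticity of $U$ are both essential to our proof. The first permits the regularization of multiple collisions, and the second permits the continuation of periodic tori to infinite energy. Our result says nothing about stronger singularities at collisions. Nor does it exclude smooth integrals whose set of independence is dense but has density zero at high energy.

The arguments of Sections 2 and 3 do not depend on the type of the root system. Extending the classification to $BC_2$, $G_2$ and $F_4$ would require solving the conditions $R_r=0$ in those cases. For $BC_2$ further integrable families are known \cite{Osh}, so a longer list should be expected.

\end{document}
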